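\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\Ploc}{\mathcal{P}_{\mathrm{loc}}}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
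\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}

\title{On the global rigidity of toric Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\noindent
Let $X$ be a complex toric Fano manifold. Bien and Brion proved that $X$ has no nontrivial small deformation. We show that it has no nontrivial smooth Fano specialization either. Thus, if one member of a connected family of Fano manifolds is toric, then all members are isomorphic. There is no restriction on the dimension, the Picard number or the automorphism group.}
\end{abstract}

\section{Introduction}

Let $X$ be a Fano manifold. It is called \emph{rigid under Fano deformation} if every connected family of Fano manifolds having $X$ as a member has all its members isomorphic to $X$. In 1996, Bien and Brion \cite{BB} proved that $H^1(X,T_X)=0$ for a class of Fano manifolds which contains the toric ones and the wonderful group compactifications. For the group compactifications, the global problem raised in \cite[Section 4.5]{BB} was solved by Fu and Li \cite{FL}. We consider the toric case.

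\begin{question}\label{question}
Is every toric Fano manifold rigid under Fano deformation?
\end{question}

Local rigidity does not decide this. The variety of lines on the five-dimensional quadric is homogeneous, yet it specializes to a different Fano manifold \cite{PP}. For positive results on homogeneous spaces, see \cite{HM, WW}.

The answer to Question \ref{question} is known to be affirmative for projective spaces by Kobayashi and Ochiai \cite{KO}, and for their products by Li \cite{Li}. De Fernex and Hacon \cite{dFH1, dFH2} showed that Cox rings vary flatly in Fano families. This gives another proof of local rigidity, and extends it to mildly singular toric varieties (see also \cite{Tot}). It does not settle the question, since a polynomial ring has many nontrivial flat limits.

We answer Question \ref{question} in all dimensions.

\begin{thm}[Main Theorem]\label{mainthm}
Let $\pi\colon\sX\rightarrow B$ be a smooth projective morphism onto a connected complex space, all of whose fibers are Fano manifolds. If one fiber is toric, then all fibers are isomorphic.
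\end{thm}

\begin{remark}
Neither ampleness nor smoothness can be dropped. The surface $\pr^1\times\pr^1$ specializes to the second Hirzebruch surface, whose anticanonical divisor is nef and big. The manifold $\pr^3\times\pr^2$ specializes to a singular Fano variety with $\Q$-factorial terminal Gorenstein singularities \cite{Tot}.
\end{remark}

Together with the vanishing of $H^1(X,T_X)$, the theorem has the following consequence.

\begin{corollary}
Let $X$ be a toric Fano manifold. The connected component containing $X$ of the moduli stack of Fano manifolds is the classifying stack of $\Aut(X)$.
\end{corollary}

We outline the proof. Let $X_0$ be a smooth Fano limit of $X$. We show, one divisor class at a time, that suitable limits of the toric divisors intersect properly on $X_0$. In Section \ref{loops} we prove that the class of a subvariety lying in such divisors is divisible by the product of their classes. This makes the intersections irreducible on $X_0$. To continue the induction we need them to be irreducible in the spectrum of the Cox ring too. Here we use Shokurov's upper bound for minimal log discrepancies, which was recently proved by Landi \cite{Lan}.

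Several ideas are borrowed. Equivariant classes of cycles in loop spaces and their shifts go back to Givental \cite{Giv}; for toric arc schemes see Arkhipov and Kapranov \cite{AK}. The degeneration in Lemma \ref{steenrod} is of the kind used by Lonergan \cite{Lon}. Shokurov \cite{Sho} used minimal log discrepancies to bound the dimension of flipped loci, and Proposition \ref{smallarc} is in this spirit. The last step of the induction adapts the cutting argument of \cite{KO}.

\smallskip

\noindent\textbf{Notation and terminology.}
The ground field is $\C$. A \emph{Fano manifold} is a smooth projective variety with ample anticanonical divisor, and $\NE$ denotes its cone of curves. The codimension of a closed set is the least codimension of a component; the empty set has codimension $\infty$. For a smooth variety $Y$, we write $J_e(Y)$ for the space of $e$-jets $\Spec\C[\tau]/(\tau^{e+1})\rightarrow Y$. The group $\C^*$ acts on it by rescaling $\tau$.

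Throughout, $X$ is a toric Fano manifold of dimension $n\geq 1$. We set $\Lambda:=\Pic(X)$, with dual lattice $\Lambda^\vee$, and $T:=\Spec\C[\Lambda]$. Let $d_1,\dots,d_m\in\Lambda$ be the classes of the invariant prime divisors, and let $\kappa:=\sum_id_i$ be the anticanonical class. An element $d$ of the set $\{d_1,\dots,d_m\}$ is called a \emph{weight}, and we put
\[
I(d):=\{i\mid d_i=d\},\qquad r(d):=|I(d)|.
\]
A subset $I\subset\{1,\dots,m\}$ is a \emph{face} if the corresponding divisors of $X$ have a common point. We write $d_I$ for the product $\prod_{i\in I}d_i$, in $\Sym\Lambda$ or in cohomology.

\section{Preliminaries}

\subsection{Toric Fano manifolds}

We collect some standard facts; see \cite{CLS}.

\begin{lemma}\label{toric}
\begin{enumerate}[\rm(1)]
\item\label{toric1}
A set $I$ is a face if and only if $\kappa$ lies in the cone spanned by the $d_i$ with $i\notin I$. If $I$ is a maximal face, then these $d_i$ form a basis of $\Lambda$.
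\item\label{toric2}
The weights are primitive and pairwise non-proportional, and they lie in an open half-space.
\item\label{toric3}
The ring $H^*(X,\Z)$ is torsion free and generated by $\Lambda$. The class $d_I$ is zero if $I$ is not a face. It is nonzero and primitive if $I$ is a face.
\item\label{toric4}
If $\gamma\in\Lambda^\vee$ and $\kappa\cdot\gamma>0$, then $\{i\mid d_i\cdot\gamma>0\}$ is not a face.
\item\label{toric5}
If $N$ is a face disjoint from $I(d)$ and $I\subsetneq I(d)$, then $N\cup I$ is a face.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion \eqref{toric1} expresses that $X$ is smooth and $\kappa$ is ample. Every index is omitted by some maximal face, and the effective cone is strictly convex; this gives \eqref{toric2}. Every invariant subvariety is the closure of a cell in a suitable Bia{\l}ynicki-Birula decomposition. Its class is therefore part of a basis of $H^*(X,\Z)$, which gives the primitivity in \eqref{toric3}. The last two assertions follow from \eqref{toric1}.
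\end{proof}

\subsection{The Cox ring of a specialization}\label{setting}

Until Section \ref{conclusion} we fix a smooth projective family of Fano manifolds over a smooth pointed curve, which is a product with fiber $X$ away from the marked point. Let $X_0$ be the special fiber. Since the family is topologically locally trivial, we identify $H^*(X_0,\Z)$ with $H^*(X,\Z)$ and $\Pic(X_0)$ with $\Lambda$. Then $-K_{X_0}$ has class $\kappa$.

Let $\sX$ be the base change to the completed local ring $\C[[t]]$. We extend a basis of $\Lambda$ to line bundles on $\sX$, and so obtain line bundles $L_w$ for $w\in\Lambda$. Set
\[
\sR:=\bigoplus_{w\in\Lambda}H^0(\sX,L_w),\qquad
R:=\bigoplus_{w\in\Lambda}H^0(X_0,L_w),\qquad Z:=\Spec R.
\]
The $T$-torsor $\sU:=\Spec_{\sX}\bigoplus_wL_w$ over $\sX$ is the open subset of $\Spec\sR$ on which the sections of a very ample class do not all vanish. Let $U\subset Z$ be its special fiber.

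\begin{thm}\label{cox}
\begin{enumerate}[\rm(1)]
\item\label{cox1}
{\rm(\cite{dFH1}, \cite[Corollary 4.5]{dFH2})}
One has $\sR/t\sR=R$.
\item\label{cox2}
{\rm(\cite{BCHM, HK, Bro, GOST})}
The ring $R$ is a finitely generated normal domain of dimension $m$, and $Z\setminus U$ has codimension at least two. The variety $Z$ is log terminal, and in particular Cohen--Macaulay.
\end{enumerate}
\end{thm}

It follows that $\sR$ is finitely generated over $\C[[t]]$. The ring $\sR[1/t]$ is a polynomial ring over $\C((t))$ in variables of degrees $d_1,\dots,d_m$, and $R$ has the same Hilbert function.

For a weight $d$, let $\sR_d^{\mathrm{dec}}\subset\sR_d$ consist of the elements which, in $\sR[1/t]$, are sums of products of two elements of nonzero degree. This is a saturated submodule of corank $r(d)$. We choose a basis $(x_i)_{i\in I(d)}$ of a complementary submodule. Then
\[
\C[[t]][x_1,\dots,x_m]\subset\sR\subset\C((t))[x_1,\dots,x_m]=\sR[1/t].
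\]
We denote the image of $x_i$ in $R$ by the same letter. For $I\subset\{1,\dots,m\}$, we define the subscheme
\[
D_I:=\{x_i=0\text{ for all }i\in I\}\subset X_0.
\]
Our aim is to show that $D_I$ is empty whenever $I$ is not a face.

\subsection{Minimal log discrepancies and jets}

The next theorem was conjectured by Shokurov. We state it for subvarieties; the reduction to closed points is in \cite{Amb}.

\begin{thm}[{\cite{Lan}}]\label{landi}
Let $Z$ be a log terminal variety and $Y\subsetneq Z$ an irreducible closed subset. Then there is a prime divisor over $Z$ with center $Y$ whose log discrepancy is at most $\codim Y$.
\end{thm}

We use it only through the following proposition.

\begin{proposition}\label{smallarc}
Let $Y\subset Z\setminus U$ be a $T$-invariant irreducible closed subset. Then there are a nonzero $\gamma\in\NE(X_0)\cap\Lambda^\vee$, an integer $e\geq 0$ and a $\C^*$-invariant irreducible closed subset $A\subset J_e(X_0)$ with the following properties.
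\begin{enumerate}[\rm(1)]
\item\label{smallarc1}
$\kappa\cdot\gamma+\codim A\leq\codim_ZY$.
\item\label{smallarc2}
If $\alpha$ is an arc on $X_0$ whose $e$-jet lies in $A$ and $g\in R_w$, then $\ord_\alpha g+w\cdot\gamma\geq 0$. The inequality is strict if $g$ vanishes on $Y$.
\item\label{smallarc3}
The class of $A$ in $H^*_{\C^*}(J_e(X_0),\Z)=H^*(X_0,\Z)[z]$ is nonzero.
\end{enumerate}
\end{proposition}

\begin{proof}
The minimal log discrepancy at the generic point of $Y$ is computed on a $T$-equivariant log resolution of the ideal of $Y$. So Theorem \ref{landi} gives a $T$-invariant divisorial valuation $v$ with center $Y$ and log discrepancy $a_Z(v)\leq\codim_ZY$. Its restriction $v_0$ to $\C(X_0)$ is trivial or a positive integral multiple of a divisorial valuation.

Trivialize $U\rightarrow X_0$ near the generic point of the center of $v_0$. By invariance, there is $\gamma\in\Lambda^\vee$ such that
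\[
v\Bigl(\sum_w f_w\chi^w\Bigr)=\min_w\bigl(v_0(f_w)+w\cdot\gamma\bigr)
\]
for $f_w\in\C(X_0)$. If $\omega$ is a local generator of $K_{X_0}$, then a generator of $K_Z$ is, up to a unit, the product of $\chi^\kappa\omega$ with the invariant volume form of $T$. Hence
\[
a_Z(v)=\kappa\cdot\gamma+a_{X_0}(v_0).
\]
For a very ample $w$ and a general $g\in R_w$, we have $w\cdot\gamma=v(g)>0$, since $g$ vanishes on $Z\setminus U$. Thus $\gamma$ is a nonzero element of $\NE(X_0)$.

By \cite{ELM}, the valuation $v_0$ is the order of vanishing along a general arc of an irreducible closed cylinder of codimension $a_{X_0}(v_0)$ in the arc space of $X_0$. This cylinder is invariant under rescaling. (If $v_0$ is trivial, it is the whole arc space.) It is the preimage of some $A\subset J_e(X_0)$, and \eqref{smallarc1} and \eqref{smallarc2} follow.

Let $V\subset X_0$ be the image of $A$. It is closed, as $A$ is $\C^*$-invariant. The term of the class of $A$ of lowest degree in $H^*(X_0)$ is $c\,[V]\,z^{\codim A-\codim V}$. Here $c$ is the multidegree of a general fiber of $A\rightarrow V$ in an affine space with positive weights, so $c>0$. Since $X_0$ is projective, $[V]\neq 0$. This proves \eqref{smallarc3}.
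\end{proof}

\section{Cycles in the loop space}\label{loops}

In this section $\ell$ is an odd prime. We set $O:=\C[[\tau]]$ and make it a $\C[[t]]$-algebra by
\[
t=\tau^\ell.
\]
The group $G:=T\times\mu_\ell$ acts on $\C((\tau))^m$, where $T$ acts through $d_1,\dots,d_m$ and $\mu_\ell$ rescales $\tau$. For $\gamma\in\Lambda^\vee$, we write $\tau^\gamma$ for the map which multiplies the $i$-th coordinate by $\tau^{d_i\cdot\gamma}$.

\subsection{A stratification}

We evaluate $g\in\sR$ at a point $x\in\C((\tau))^m$ and write $g(x)=\sum_jg_j(x)\tau^j$. In particular, the $x_{i,j}$ are the coordinates of $x$. Set
\[
W:=\{x\mid g(x)\in O\text{ for all }g\in\sR\}=(\Spec\sR)(O)\subset O^m,
\]
\[
W_0:=\sU(O)\subset W,\qquad W_\gamma:=\tau^\gamma W_0.
\]
A \emph{cylinder} is the preimage of a constructible subset of
\[
\A_M:=\tau^{-M}O^m/\tau^MO^m
\]
for some $M$. All geometric notions for cylinders refer to their images in $\A_M$ for large $M$.

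The map $(x_1,\dots,x_m)\colon\sU\rightarrow\A^m_{\C[[t]]}$ is an open immersion on generic fibers, and $U$ is irreducible. Hence its Jacobian is $t^a$ times a unit for some $a\geq 0$. The next lemma is a form of the change of variables of \cite{DL}. It holds for $\ell=1$ as well.

\begin{lemma}\label{stratum}
The set $W$ is a closed cylinder, and $W_0$ is an open subcylinder of $W$. The cylinder $W_0$ is smooth and irreducible, of codimension $\ell a$ in $O^m$. For $0\leq e<\ell$, the truncation $W_0\rightarrow J_e(U)$ is an iterated affine bundle.
\end{lemma}

\begin{proof}
Choose $b\geq a$ such that $t^bg\in\C[[t]][x]$ for all $g$ in a finite set of generators of $\sR$. For such $g$ and $x\in O^m$, the class of $g(x)$ modulo $\tau^{M-\ell b}$ is a polynomial function of $x$ modulo $\tau^M$. This gives the first assertion. It also gives a morphism
\[
\psi\colon W_0/\tau^MO^m\rightarrow\sU(O/\tau^{M-\ell b}).
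\]
For $M>2\ell b$, the map
\[
\sU(O/\tau^M)\rightarrow\sU(O/\tau^{M-\ell b})\times(O/\tau^M)^m
\]
is a morphism of affine bundles over $\sU(O/\tau^{M-\ell b})$. Its linear part is the Jacobian matrix modulo $\tau^{\ell b}$, whose kernel has constant dimension $\ell a$. So its image, which is the graph of $\psi$, is an affine bundle of total dimension $mM-\ell a$. Since $\sU$ is smooth over $\C[[t]]$, the successive truncations of $\sU(O/\tau^{M-\ell b})$ are affine bundles. Finally, $\sU(O/\tau^{e+1})=J_e(U)$ for $e<\ell$.
\end{proof}

From now on we normalize codimensions of cylinders by $\codim W_0=0$. Since $\kappa=\sum_id_i$, we have
\[
\codim\tau^\gamma C=\codim C+\kappa\cdot\gamma.
\]

As $\sX$ is proper and $\sU$ is a $T$-torsor, the set $\sU(\C((\tau)))$ is the disjoint union of the \emph{strata} $W_\gamma$. If $w$ is base point free on $X_0$, then $L_w$ is base point free by Theorem \ref{cox} \eqref{cox1}, and therefore
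\begin{equation}\label{order}
\min_{g\in\sR_w}\ord g(x)=w\cdot\gamma\qquad\text{for }x\in W_\gamma.
\end{equation}
We call a cylinder \emph{admissible} if it is closed and $G$-invariant and meets $W_\gamma$ only for $\gamma\in\NE(X_0)$. By \eqref{order}, $W$ is admissible.

Fix $h>0$ with $h\kappa$ very ample on $X_0$, and define the \emph{depth}
\[
\delta(x):=\frac1h\min_{g\in\sR_{h\kappa}}\ord g(x).
\]
It equals $\kappa\cdot\gamma$ on $W_\gamma$, and $\infty$ outside the strata. A nonzero polynomial cannot vanish on a nonempty cylinder. Applying \eqref{order} to finitely many very ample classes spanning $\Lambda_\Q$, we see that every irreducible closed cylinder has a dense open subset inside one stratum. Hence \emph{a closed cylinder on which $\delta\geq s$ has codimension at least $s$}. Since $\kappa$ is ample on $X_0$, we have $\delta\geq 1$ on $W\setminus W_0$.

\subsection{Equivariant classes}

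We use cohomology with coefficients in $\F_\ell$. Set
\[
\sP:=H_G^{\mathrm{even}}(\mathrm{pt})=\Sym(\Lambda\otimes\F_\ell)[z],\qquad H:=H^*(X_0,\F_\ell).
\]
We grade $\sP$ by polynomial degree. For $g\in\sR_w$, the function $g_j$ is semi-invariant, and we fix signs so that its character has class $w+jz$. By Lemma \ref{stratum}, $H_G^{\mathrm{even}}(W_0)=H[z]$, and this is a quotient of $\sP$. The map $\tau^\gamma$ is equivariant up to an automorphism of $G$, which acts on $\sP$ by
\[
\sigma_\gamma(w)=w+(w\cdot\gamma)z,\qquad\sigma_\gamma(z)=z.
\]
In particular, $\sP\rightarrow H_G^{\mathrm{even}}(W_\gamma)$ is surjective for every $\gamma$.

\begin{lemma}\label{steenrod}
Let $S\in\sP$ be the class of $\overline{W_0}$ in $O^m$. For large $\ell$, it is nonzero and $\sigma_\gamma(S)=S$ for all $\gamma$.
\end{lemma}

\begin{proof}
Let $E\subset(\C[t]/t^M)^m$ be the analogue of $\overline{W_0}$ for $\ell=1$. It has codimension $a$. Its $T$-equivariant class $S_1\in\Sym\Lambda$ is nonzero, because the weights lie in an open half-space. We take $\ell$ so large that $S_1$ is nonzero modulo $\ell$.

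For $\varepsilon\in\C$, put $t=\tau^\ell-\varepsilon$. The spaces $(\C[\tau]/t^M)^m$ form a $G$-equivariant vector bundle over the $\varepsilon$-line. For $\varepsilon\neq 0$, the fiber is a product of $\ell$ copies of $(\C[t]/t^M)^m$, which $\mu_\ell$ permutes cyclically. It contains $E^\ell$. With $b$ as in the proof of Lemma \ref{stratum}, the closed conditions $(t^bg)(x)\equiv 0\bmod t^b$ hold on $E^\ell$. So the limit cycle of $E^\ell$ at $\varepsilon=0$ lies in $W$. It has codimension $\ell a$ in $O^m$, whereas $W\setminus W_0$ has larger codimension. Thus $[E^\ell]$ is a scalar multiple of $S$.

We claim that $[E^\ell]$ is the total Steenrod power of $S_1$, that is, the image of $S_1$ under the ring homomorphism given by
\[
w\mapsto\prod_{j\in\F_\ell}(w+jz)=w^\ell-z^{\ell-1}w.
\]
Indeed, this formula holds when $E$ is replaced by a coordinate subspace. In general, we degenerate $E$ to a sum of coordinate subspaces and expand the $\ell$-th power. The mixed terms form free $\mu_\ell$-orbits. Their classes are transfers from $T$ to $G$, and these vanish modulo $\ell$.

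The Steenrod power is fixed by every $\sigma_\gamma$, and it equals $S_1^\ell\neq 0$ at $z=0$. The lemma follows.
\end{proof}

We always take $\ell$ as in Lemma \ref{steenrod}. For a closed $G$-invariant cylinder $C$, consider the image of the cohomology with supports $H^{\mathrm{even}}_{G,C}(\A_M)$ in $\sP$. We divide it by the class
\[
S\prod_i\prod_{-M\leq j<0}(d_i+jz)
\]
of $\overline{W_0}$ in $\A_M$, and denote the result by $\sI(C)$. It is a graded $\sP$-submodule of the fraction field of $\sP$, and it does not depend on large $M$. If $C$ is irreducible, its fundamental class gives an element $f_C\in\sI(C)$ of degree $\codim C$. Put
\[
Q_\gamma:=\frac{\prod_i\prod_{0\leq j<d_i\cdot\gamma}(d_i+jz)}{\prod_i\prod_{d_i\cdot\gamma\leq j<0}(d_i+jz)}.
\]
We have two rules:
\begin{gather}
(w+jz)\,\sI(C)\subset\sI(C\cap\{g_j=0\})\qquad\text{for }g\in\sR_w,\label{cut}\\
\sI(\tau^\gamma C)=Q_\gamma\,\sigma_\gamma(\sI(C)),\qquad f_{\tau^\gamma C}=Q_\gamma\,\sigma_\gamma(f_C).\label{shift}
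\end{gather}
The first is the cup product with the Euler class localized by $g_j$. The second follows from Lemma \ref{steenrod} by comparing the normalizing factors. In particular, $f_{\overline{W_\gamma}}=Q_\gamma$.

If $C$ is admissible, a class with supports in $C$ restricts over the open set $\{\delta\leq 0\}$ to a class with supports in $C\cap W_0$. By the Thom isomorphism for $W_0$, it gives an element of $H_G^{\mathrm{even}}(W_0)=H[z]$. We call this its \emph{restriction to $W_0$}.

\begin{proposition}\label{generation}
Let $C$ be an admissible cylinder and $f\in\sI(C)$ an element of degree $c$. Let $\Gamma\subset\NE(X_0)\cap\Lambda^\vee$ be a submonoid containing every $\gamma$ with
\[
\codim\bigl((C\cup W)\cap W_\gamma\bigr)\leq c.
\]
Then
\[
f=\sum_{\gamma\in\Gamma,\ \kappa\cdot\gamma\leq c}P_\gamma Q_\gamma\qquad\text{with }P_\gamma\in\sP.
\]
Given a class with supports in $C$ which represents $f$, we may take $P_0$ to represent its restriction to $W_0$.
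\end{proposition}

\begin{proof}
We may assume that $c\geq 0$, since $\codim C\geq 0$. As $\kappa$ is ample, only finitely many lattice points of $\NE(X_0)$ satisfy $\kappa\cdot\gamma\leq c$. Thus
\[
E:=C\cup\bigcup_{\gamma\in\Gamma,\ \kappa\cdot\gamma\leq c}\tau^\gamma W
\]
is an admissible cylinder. Set $E_s:=E\cap\{\delta\geq s\}$. Then $E_0=E$ and $\codim E_{c+1}>c$. For $0\leq s\leq c$, the set $E_s\setminus E_{s+1}$ is the disjoint union of the finitely many pieces $E\cap W_\gamma$ with $\kappa\cdot\gamma=s$. Each piece is cut out by the closed set $\tau^\gamma W$, so each is open and closed.

If $\gamma\in\Gamma$, the piece is the whole of $W_\gamma$. If $\gamma\notin\Gamma$, it has codimension greater than $c$. Indeed, this holds for $C\cap W_\gamma$ by assumption. If $\gamma'\in\Gamma$ and
\[
\tau^{\gamma'}W\cap W_\gamma=\tau^{\gamma'}(W\cap W_{\gamma-\gamma'})
\]
has codimension at most $c$, then $\gamma-\gamma'\in\Gamma$, and hence $\gamma\in\Gamma$.

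Now take a class of normalized degree $c$ with supports in $E_s$, and restrict it to the complement of $E_{s+1}$. It vanishes on the pieces with $\gamma\notin\Gamma$ for dimension reasons. On $W_\gamma$ with $\gamma\in\Gamma$, it equals $P_\gamma[\overline{W_\gamma}]$ for some $P_\gamma\in\sP$, because $W_\gamma$ is smooth and $\sP$ surjects onto its even cohomology. After we subtract these terms, the class lifts to one with supports in $E_{s+1}$. We repeat this for $s=0,\dots,c$. The last remainder is zero.
\end{proof}

Let $\Ploc$ be the localization of $\sP$ at the prime ideal generated by $\Lambda$. For $w\in\Lambda$, the element $w+jz$ is a unit in it unless $\ell$ divides $j$. Since $\Lambda$ is nilpotent in $H$, the map $\sP\rightarrow H[z]$ extends to
\[
\res\colon\Ploc\rightarrow H\otimes\F_\ell(z).
\]

\begin{corollary}\label{restriction}
Fix an integer $c$, and let $\ell$ be large in terms of $c$. Let $C$ be admissible, and let $f\in\sI(C)$ be homogeneous of degree at most $c$. Then $f\in\Ploc$, and $\res(f)$ is the restriction to $W_0$ of any class representing $f$. In particular, if $C\cap W_0$ lies over a closed subset $V\subset X_0$, then
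\[
\res(f)\in H^{\geq 2\codim V}[z].
\]
\end{corollary}

\begin{proof}
We apply Proposition \ref{generation} with $\Gamma=\NE(X_0)\cap\Lambda^\vee$. Take $\ell>|d_i\cdot\gamma|$ for all $i$ and all $\gamma\in\Gamma$ with $\kappa\cdot\gamma\leq c$. Then each $Q_\gamma$ is a unit of $\Ploc$ times $\prod_{d_i\cdot\gamma>0}d_i$. For $\gamma\neq 0$, this product vanishes in $H$ by Lemma \ref{toric} \eqref{toric4}. Hence $\res(f)=\res(P_0)$. For the last assertion, this class vanishes over $X_0\setminus V$, and restriction to $X_0\setminus V$ is injective in degrees less than $2\codim V$.
\end{proof}

\subsection{Divisibility}

For $\gamma\in\Lambda^\vee_\R$, set $N(\gamma):=\{i\mid d_i\cdot\gamma<0\}$.

\begin{definition}
A pair $(N,d)$ of a face $N$ and a weight $d$ is a \emph{wall} if $N=N(\gamma)$ for some $\gamma\in\Lambda^\vee_\R$ which vanishes on $d$ and on no other weight. A weight $d$ is \emph{good} if there is a wall $(N,d)$ with
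\[
\codim D_{N\cup I(d)}\geq|N|+r(d).
\]
Otherwise $d$ is \emph{bad}. A set of indices $I$ is good if $d_i$ is good for all $i\in I$.
\end{definition}

By Proposition \ref{generation}, there is an integer $K$, independent of $\ell$, such that
\begin{equation}\label{denominator}
\prod_i\prod_{-K\leq j<0}(d_i+jz)
\end{equation}
is a common denominator for the elements of $\sI(W)$ of degree at most $2m$. For large $\ell$, the forms $d+jz$, with $d$ a weight and $-K\leq j\leq 0$, are pairwise non-associate primes of $\sP$.

The following proposition is the key point. It shows that one intersection on $X_0$ controls the classes of all cylinders of bounded codimension.

\begin{proposition}\label{divisibility}
Let $(N,d)$ be a wall and $r:=r(d)$. Let $0\leq b\leq r$ satisfy $\codim D_{N\cup I(d)}\geq|N|+b$. For large $\ell$, every closed invariant cylinder $C\subset W$ and every homogeneous $f\in\sI(C)$ of degree at most $2m$ have the following properties.
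\begin{enumerate}[\rm(1)]
\item\label{div1}
$\ord_{d+jz}f\geq b-r$ for $-K\leq j<0$.
\item\label{div2}
If $x_{i,0}=0$ on $C$ for all $i\in I(d)$, then $\ord_df\geq b$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat both assertions together, putting $j=0$ in \eqref{div2}. In both cases $\ord x_i>j$ on $C$ for all $i\in I(d)$. We may assume that $f\neq 0$. Write $f=(d+jz)^eu$, where the numerator and the denominator of $u$ are prime to $d+jz$. By \eqref{denominator}, their degrees are bounded independently of $\ell$.

We choose $\gamma\in\Lambda^\vee$ such that
\[
d\cdot\gamma=j,\qquad d_i\cdot\gamma<0\ \ (i\in N),\qquad d_i\cdot\gamma>0\ \ (i\notin N\cup I(d)),
\]
and such that $\sigma_{-\gamma}(u)$ is a unit of $\Ploc$. We can take $\gamma$ from a finite set independent of $\ell$, $C$ and $f$. Indeed, $d$ is primitive and $(N,d)$ is a wall, so the displayed conditions hold on arbitrarily large boxes in the affine lattice $\{d\cdot\gamma=j\}$. The last condition asks that a nonzero polynomial over $\F_\ell$ of bounded degree on this hyperplane does not vanish at $\gamma$. Such a polynomial cannot vanish on a box whose sides have more points than its degree and fewer than $\ell$.

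Fix finitely many base point free classes $w$ which span the nef cone of $X_0$. For each of them, cut $C$ by the functions $g_k$, where $g$ runs over a basis of $\sR_w$ and $0\leq k<w\cdot\gamma$. Call the result $C'$. On $C'$ we have $\ord g\geq w\cdot\gamma$ for all $g\in\sR_w$. By \eqref{order}, the cylinder $C'':=\tau^{-\gamma}C'$ is admissible. By \eqref{cut} and \eqref{shift},
\[
f'':=Q_{-\gamma}\,\sigma_{-\gamma}\Bigl(f\prod(w+kz)\Bigr)\in\sI(C''),
\]
where the product runs over the cuts. The degree of $f''$ is bounded independently of $\ell$. So we may assume that Corollary \ref{restriction} applies to it, and that $\ell$ exceeds all $|w\cdot\gamma|$ and $|d_i\cdot\gamma|$.

Each $\sigma_{-\gamma}(w+kz)$ is then a unit of $\Ploc$, and $\sigma_{-\gamma}(d+jz)=d$. Up to a unit, $Q_{-\gamma}$ equals $d_Nd^r$ if $j<0$, and $d_N$ if $j=0$. Thus
\[
f''=(\text{unit})\cdot d_Nd^s,\qquad
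s:=\begin{cases}e+r&\text{if }j<0,\\ e&\text{if }j=0.\end{cases}
\]
Since $f''\in\Ploc$, we have $s\geq 0$. We must show that $s\geq b$.

On $C''$ we have $\ord x_i>0$ for all $i\in N\cup I(d)$. Hence $C''\cap W_0$ lies over $D_{N\cup I(d)}$, and Corollary \ref{restriction} gives
\[
\res(f'')\in H^{\geq 2(|N|+b)}[z].
\]
Assume that $s<b$. Then the lowest term of $\res(f'')$ vanishes, that is, $d_Nd^s=0$ in $H$. Since $s<r$, this contradicts Lemma \ref{toric} \eqref{toric3} and \eqref{toric5}.
\end{proof}

\begin{corollary}\label{gooddiv}
Let $I$ be a good set and $\ell$ be large. Let $C\subset W$ be a closed invariant cylinder on which $x_{i,0}=0$ for all $i\in I$. Then every homogeneous $f\in\sI(C)$ of degree at most $m$ is divisible by $d_I$ in $\Ploc$.
\end{corollary}

\begin{proof}
We have $f\in\Ploc$ by Corollary \ref{restriction}. Let $d$ be a good weight. Cut $C$ by the $x_{i,0}$ with $i\in I(d)\setminus I$. By \eqref{cut} and Proposition \ref{divisibility} \eqref{div2}, we get
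\[
\ord_df+|I(d)\setminus I|\geq r(d).
\]
Hence $\ord_df\geq|I\cap I(d)|$. Since $\Ploc$ is factorial, the assertion follows.
\end{proof}

We now return to integral classes on $X_0$. For an irreducible closed subset $V\subset X_0$, let $C(V)$ be the closure of its preimage in $W_0$. If $V\subset D_I$, then $x_{i,0}=0$ on $C(V)$ for all $i\in I$.

\begin{lemma}\label{integral}
Assume that $f_{C(V)}$ is divisible by $d_I$ in $\Ploc$ for all large $\ell$. Then $I$ is a face and $\codim V\geq|I|$. If equality holds, then $[V]$ is a positive integral multiple of $d_I$ in $H^*(X_0,\Z)$.
\end{lemma}

\begin{proof}
By Corollary \ref{restriction}, $\res(f_{C(V)})=[V]$. So $[V]$ lies in the ideal generated by $d_I$ modulo every large prime. The class $[V]$ is nonzero and $H^*(X_0,\Z)$ is torsion free. Thus $d_I\neq 0$ and $\codim V\geq|I|$. If equality holds, the two classes are proportional modulo all large primes, hence over $\Q$. The ratio is an integer because $d_I$ is primitive. It is positive because both classes have positive anticanonical degree.
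\end{proof}

\begin{corollary}\label{goodstrata}
Let $I$ be a good set. If $I$ is not a face, then $D_I$ is empty. If $I$ is a face, then $D_I$ is reduced and irreducible of codimension $|I|$.
\end{corollary}

\begin{proof}
Corollary \ref{gooddiv} and Lemma \ref{integral} apply to each component of $D_I$. This proves the first assertion. If $I$ is a face, then $d_I\neq 0$, so $D_I$ is not empty. All its components have codimension $|I|$, and its cycle has class $d_I$. As the class of each component is a positive integral multiple of $d_I$, there is just one component, and it has multiplicity one. A generically reduced complete intersection is reduced.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

\subsection{All weights are good}

Assume that there is a bad weight. We call a wall $(N,d)$ \emph{critical} if $N$ is good and $d$ is bad.

\begin{lemma}\label{slide}
Let $\gamma\in\Lambda^\vee_\R$ be negative on some bad weight. Then there is $\gamma'\in\Lambda^\vee_\R$ such that $N(\gamma')$ is a good subset of $N(\gamma)$, and $\gamma'$ vanishes on exactly one weight, which is bad.
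\end{lemma}

\begin{proof}
Take a general $\eta\in\Lambda^\vee_\R$ which is positive on all weights. Let $s>0$ be the least number such that $\gamma':=\gamma+s\eta$ is nonnegative on all bad weights. Since the weights are pairwise non-proportional and $\eta$ is general, $\gamma'$ vanishes on only one weight.
\end{proof}

Critical walls exist. Indeed, let $d_i$ be bad and let $I$ be a maximal face with $i\notin I$. By Lemma \ref{toric} \eqref{toric1}, there is $\gamma$ with $d_i\cdot\gamma<0$ and $N(\gamma)\subset I\cup\{i\}$. The set $N(\gamma')$ given by Lemma \ref{slide} lies in $I$, so it is a face.

We fix a critical wall $(N,d)$ for which $k:=|N|$ is minimal, and set $r:=r(d)$. We shall prove that $d$ is good.

\begin{lemma}\label{polynomial}
For large $\ell$, every homogeneous element of $\sI(W)$ of degree at most $k$ lies in $\sP$.
\end{lemma}

\begin{proof}
Let $\gamma\in\NE(X_0)\cap\Lambda^\vee$ be negative on some bad weight, and let $\gamma'$ be as in Lemma \ref{slide}. If $N(\gamma')$ is a face, then it belongs to a critical wall, so $|N(\gamma')|\geq k$. Whether it is a face or not, Corollary \ref{goodstrata} gives $\codim D_{N(\gamma')}\geq k$.

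If $y\in W_0$ and $\tau^\gamma y\in W$, then $\ord y_i\geq-d_i\cdot\gamma>0$ for all $i\in N(\gamma')$. Thus $y$ lies over $D_{N(\gamma')}$. Therefore
\[
\codim(W\cap W_\gamma)\geq\kappa\cdot\gamma+k>k.
\]
So we can apply Proposition \ref{generation} with the monoid of those $\gamma\in\NE(X_0)\cap\Lambda^\vee$ which are nonnegative on all bad weights. It shows that the only possible poles of our element are the $d'+jz$ with $d'$ good and $-K\leq j<0$. These are excluded by Proposition \ref{divisibility} \eqref{div1}.
\end{proof}

\begin{proposition}\label{prime}
The $x_i$ with $i\in N$ form a regular sequence in $R$, and they generate a prime ideal.
\end{proposition}

\begin{proof}
Let $Z_N\subset Z$ be their zero scheme. Assume that a component $Y$ of $Z_N$ lies in $Z\setminus U$. It is $T$-invariant, and $\codim_ZY\leq k$. Let $\gamma$ and $A\subset J_e(X_0)$ be given by Proposition \ref{smallarc}. They do not depend on $\ell$. For $\ell>e$, let $C_A$ be the closure of the preimage of $A$ in $W_0$, and put $C:=\tau^\gamma C_A$. Then
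\[
\codim C=\kappa\cdot\gamma+\codim A\leq k.
\]

Let $y\in W_0$ lie over $A$, and let $g\in\sR_w$. Modulo $\tau^\ell$, the point $y$ lies over the truncation of an arc on $X_0$ whose $e$-jet is in $A$. By Proposition \ref{smallarc} \eqref{smallarc2},
\[
\ord g(y)\geq\min\{\ell,-w\cdot\gamma\},\qquad
\ord y_i\geq\min\{\ell,1-d_i\cdot\gamma\}\quad(i\in N).
\]
We apply this to a finite set of generators of $\sR$. For large $\ell$, it shows that $C\subset W$ and that $x_{i,0}=0$ on $C$ for all $i\in N$.

By Lemma \ref{polynomial} and Corollary \ref{gooddiv}, $f_C$ is a polynomial of degree at most $k$ which is divisible by $d_N$. So $f_C=\lambda d_N$ for some $\lambda\in\F_\ell$. We have $\delta\geq\kappa\cdot\gamma>0$ on $C$. Hence $C$ misses $W_0$, and $\res(f_C)=0$. As $N$ is a face, we get $\lambda=0$. By \eqref{shift}, $f_{C_A}=0$.

On the other hand, $\res(f_{C_A})$ is the class of $A$ modulo $\ell$, by Corollary \ref{restriction}. It is nonzero for large $\ell$ by Proposition \ref{smallarc} \eqref{smallarc3}. This is a contradiction.

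Thus $Z_N\cap U$ is dense in $Z_N$. It is a $T$-torsor over $D_N$, so it is integral of codimension $k$ by Corollary \ref{goodstrata}. Since $R$ is Cohen--Macaulay, the sequence is regular and $Z_N$ is integral.
\end{proof}

\begin{corollary}\label{independent}
The sections $x_i$ with $i\in I(d)$ are linearly independent on $D_N$.
\end{corollary}

\begin{proof}
Let $\mathfrak p\subset R$ be the prime ideal of Proposition \ref{prime}. Then $R/\mathfrak p$ has the Hilbert function of a polynomial ring in variables of degrees $d_i$, $i\notin N$. As $(N,d)$ is a wall, the only monomials of degree $d$ in these variables are the $r$ variables of degree $d$. So $\mathfrak p_d$ has codimension $r$ in $R_d$.

The space $\mathfrak p_d$ lies in the image of $\sR_d^{\mathrm{dec}}$, which also has codimension $r$. Hence the two spaces are equal. By our choice of the $x_i$, those with $i\in I(d)$ form a basis of $(R/\mathfrak p)_d$. Finally, $(R/\mathfrak p)_d$ injects into $H^0(D_N,L_d)$, because $Z_N$ is integral and meets $U$.
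\end{proof}

\begin{proposition}\label{dgood}
One has $\codim D_{N\cup I(d)}\geq k+r$.
\end{proposition}

\begin{proof}
The sections of Corollary \ref{independent} define a rational map
\[
\varphi\colon D_N\dashrightarrow\pr^{r-1}
\]
with base locus $D_{N\cup I(d)}$. The closure $Y$ of its image is irreducible and spans $\pr^{r-1}$. Assume that the base locus has codimension $b<r$ in $D_N$. Then $b\geq 1$. Let $V$ be a component of this codimension.

For large $\ell$, the element $f_{C(V)}$ is divisible by $d_N$ by Corollary \ref{gooddiv}. It is divisible by $d^b$ by Proposition \ref{divisibility} \eqref{div2}. By Lemma \ref{integral}, $[V]$ is a positive integral multiple of $d_Nd^b$.

For $s\leq b$, let $E_s$ be the intersection of $s$ general members of the linear system on $D_N$. It contains $V$, has pure codimension $s$ in $D_N$, and has class $d_Nd^s$. Comparing anticanonical degrees, we find that $E_b=V$ as cycles. Thus $E_b$ lies in the base locus, and $\dim Y\leq b-1$. No component of $E_{b-1}$ lies in the base locus, so $\dim Y=b-1$.

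The cycle $E_{b-1}$ is therefore the sum of the closures of $\deg Y$ general fibers of $\varphi$. These all have the same class, so $d_Nd^{b-1}$ is divisible by $\deg Y$ in $H^*(X_0,\Z)$. This class is primitive by Lemma \ref{toric} \eqref{toric3} and \eqref{toric5}. Hence $\deg Y=1$, and $Y$ is a linear space of dimension $b-1<r-1$. This is impossible, since $Y$ spans $\pr^{r-1}$.
\end{proof}

Proposition \ref{dgood} says that $d$ is good, contrary to the choice of $(N,d)$. Therefore every weight is good.

\subsection{End of the proof}\label{conclusion}

We first show that $X_0\simeq X$ in the situation of Section \ref{setting}. By Corollary \ref{goodstrata}, $D_I$ is empty for every $I$ which is not a face. Hence the $T$-equivariant map
\[
(x_1,\dots,x_m)\colon U\rightarrow\A^m
\]
lands in the open set whose quotient by $T$ is $X$. It descends to a morphism $\phi\colon X_0\rightarrow X$ which induces the identity on $\Lambda$. Since $\phi^*(-K_X)=-K_{X_0}$ is ample, $\phi$ is finite. Since $(-K_{X_0})^n=(-K_X)^n$, it has degree one. As $X$ is normal, $\phi$ is an isomorphism.

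Now let $\pi\colon\sX\rightarrow B$ be as in Theorem \ref{mainthm}, with a toric fiber $X$. Let $B'\subset B$ be the set of points whose fiber is isomorphic to $X$. It is open, since $H^1(X,T_X)=0$ by \cite{BB}.

Let $X_0$ be the fiber over a point of the closure of $B'$. We embed the nearby fibers by a large multiple of the anticanonical bundle. Then the Hilbert point of $X_0$ lies in the closure of the orbit of the Hilbert point of $X$ under the projective linear group. Choose a smooth pointed curve mapping to this closure, such that the marked point goes to $X_0$ and the other points go into the orbit. After passing to a finite cover and shrinking, the punctured curve lifts to the group. We obtain a family as in Section \ref{setting}, and so $X_0\simeq X$.

Thus $B'$ is closed as well, and $B'=B$. This proves Theorem \ref{mainthm}.\qed

\end{document}
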